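\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\rd}{\,{\rm d}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\qed}{\hfill$\square$\par\medskip}
\newcommand{\proof}{\noindent{\sl Proof.~}}
\newcommand{\step}[2]{\par\smallskip\noindent$\bullet$~\textsc{Step #1.} \textit{#2.} }

\title{\bf Two-Sided Pointwise Estimates and Optimal Initial Data\\ for Fractional Nonlinear Diffusion Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the size of every nonnegative distributional solution of $\partial_tu+(-\Delta)^s(u^m)=0$ in $\RR^d$, $0<s<1$, in terms of its initial trace. For $m>(d-2s)_+/d$ we obtain upper and lower bounds that agree up to a universal factor at all points and times. For $m>d/(d+2s)$ they are given by an explicit nonlinear Poisson integral, and this threshold is sharp. The estimates yield a necessary and sufficient condition for a Radon measure to be an initial trace. The corresponding solution is unique and global in time. In the very fast diffusion range we prove uniqueness for locally integrable data and matching bounds for $\int_0^tu^m$, and we characterize extinction in finite time.
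\end{abstract}

\tableofcontents

\section{Introduction}

This paper deals with the equation
\begin{equation}\label{eq}
\partial_tu+(-\Delta)^s(u^m)=0\qquad\text{in }(0,T)\times\RR^d,
\end{equation}
where $d\ge1$, $0<s<1$ and $m>0$. A \emph{solution} is a nonnegative, locally integrable function that satisfies \eqref{eq} in distributions, with $u^m(1+|x|)^{-d-2s}$ integrable on $[t_1,t_2]\times\RR^d$ for $0<t_1<t_2<T$. This last requirement only serves to give the equation a meaning. A Radon measure $\mu$ is the \emph{initial trace} of $u$ if $u(t)\to\mu$ vaguely as $t\to0$ outside a null set of times. Two exponents play a special role:
\[
m_c=\frac{(d-2s)_+}{d}<m_1=\frac{d}{d+2s}.
\]

The theory for integrable data is due to de Pablo, Quir\'os, Rodr\'iguez and V\'azquez \cite{PQRV}. Bonforte and V\'azquez \cite{BV} proved that initial mass in a ball forces a pointwise lower bound there, with different statements for $m>1$, for $m_c<m<1$ and for $m<m_c$. For $m>1$ their bound starts after a waiting time, and they posed the case of small times as an open problem. Stan and V\'azquez \cite{SV} then obtained $u\ge Ct|x|^{-d-2s}$ for large $|x|$ and small $t$, when $m>1$ and the datum is bounded below in a ball. The tails of the fundamental solutions, which change at $m_1$, were found in \cite{V}. Intrinsic Harnack inequalities for local weak solutions were recently proved by Savchenko, Skrypnik and Yevgenieva \cite{SSY} for $m_1<m<1$, and by Cassanello, De Filippis and Stanko \cite{CDS} for $m>m_c$. These two papers also bound $u(t,x)$ on both sides, by integrals of the solution itself at earlier times.

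Uniqueness is known for bounded solutions \cite{TEJ,GMP20}, and for finite measures when $m>1$ \cite{GMP15}. For $m<1$, solutions were constructed in \cite{BV} for data that are integrable against $(1+|x|)^{-\alpha}$ with $\alpha<d+2s/m$. Within this weighted class, Ruiz-Cases \cite{RC} treated measure data for $m_c<m<1$ and $d>2s$, and Boudaoud, de Pablo and Quir\'os \cite{BPQ} proved uniqueness for $m\le m_c$.

Our purpose is to find the true size of the solution in terms of arbitrary data. Define
\begin{equation}\label{radius}
r_\mu(t,y)=\sup\big\{R>0:\ t\,\mu(B_R(y))^{m-1}>R^{2s+d(m-1)}\big\},
\end{equation}
with $\sup\emptyset=0$, and $0^{m-1}=\infty$ if $m<1$. We prove that for $m>m_1$ every solution satisfies
\begin{equation}\label{main}
u(t,x)\asymp\int_{\RR^d}\frac{r_\mu(t,y)^{2s}}{\big(r_\mu(t,y)+|x-y|\big)^{d+2s}}\rd\mu(y)\qquad\text{for all }t>0,\ x\in\RR^d,
\end{equation}
with constants that depend only on $m,s,d$. Moreover, $\mu$ is the trace of a solution if and only if
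\begin{equation}\label{crit}
\int_{\RR^d}\frac{r_\mu(1,y)^{2s}}{(1+|y|)^{d+2s}}\rd\mu(y)<\infty .
\end{equation}
For $m\ne1$ we know of no earlier matching bounds for general data, nor of an earlier description of all possible traces.

\medskip
\noindent\textbf{Outline of the paper and main results.}
Section \ref{s.L1} contains a weighted $L^1$ inequality between a locally bounded solution and an arbitrary one. It is what allows us to dispense with regularity and growth assumptions. Section \ref{s.meas} constructs solutions with measure data.

The main results are stated in Section \ref{s.two}. Theorem \ref{t.gen} gives matching bounds and the existence criterion for all $m>m_c$, through an extremal problem that involves only $\mu$. Theorem \ref{t.exp} is the explicit form \eqref{main}--\eqref{crit}, and is derived in Section \ref{s.exp}. There we also find the best lower bound that depends only on the mass in a ball (Corollary \ref{c.low}). It settles the small-time problem of \cite{BV} and improves the bound of that paper for $m_1<m<1$. Section \ref{s.trace} shows that every solution has a trace and is determined by it, which completes the proofs.

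Section \ref{s.vfd} covers very fast diffusion. We obtain unconditional uniqueness for locally integrable data, matching bounds for $\int_0^tu^m$, and the extinction time up to a universal factor. Our pointwise bounds for $u$ itself do not match in this range. The Appendix collects the known facts and the linear tools that we use.

\medskip
\noindent\textsc{About the linear equation.} If $m=1$, then $r_\mu=t^{1/2s}$, and \eqref{main}--\eqref{crit} become the known results for the fractional heat equation \cite{BSV}. From now on $m\ne1$.

\medskip
\noindent\textsc{Notations.} We write $L=(-\Delta)^s$, $\psi_R(x)=(R+|x|)^{-d-2s}$, $\psi=\psi_1$, $L^1_s=L^1(\psi\rd x)$, and $w(t)=\int_0^tu^m\rd\tau$. Balls are open and measures are nonnegative. For $m>m_c$ we put
\[
\vartheta=\frac1{2s+d(m-1)},\qquad\kappa=\frac{2s}{m-1},\qquad\omega=d\vartheta(m-1)_+<1 .
\]
Note that $m\kappa=\kappa+2s$ and $(m-1)(d+\kappa)=1/\vartheta$. Also, $\kappa<-d$ for $m_c<m<1$, and $\kappa<-d-2s$ for $m_1<m<1$. We fix $\chi\in C_c^\infty(B_{3/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Then $\chi_R=\chi(\cdot/R)$ satisfies $|L\chi_R|\le CR^d\psi_R$. Unless otherwise stated, $c$, $C$ and the constants in $\asymp$ depend only on $m,s,d$. The semigroup $S_t$ and the kernels $\eta_r,G_r,k_r$ are described in the Appendix.

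\section{Weighted $L^1$ estimates and comparison}\label{s.L1}

Every solution has a set of \emph{regular times}, of full measure, at which $u(t)\in L^1_\loc$ and between which
\begin{equation}\label{int}
u(t)+L\int_\tau^tu^m=u(\tau)
\end{equation}
holds in distributions. We count $0$ as regular if the trace $u(0)$ is a function and $w(t)\in L^1_s$.

\begin{thm}[Weighted $L^1$ estimate]\label{t.kato}
Let $m>0$ and let $\tau<t$ be regular times of two solutions $u_1,u_2$. Assume that $u_1$ is locally bounded in $[\tau,t]\times\RR^d$. Then for all $0\le\varphi\in C_c^\infty(\RR^d)$,
\[
\int(u_1-u_2)_+(t)\,\varphi+\int_\tau^t\!\!\int(u_1^m-u_2^m)_+\,L\varphi\le\int(u_1-u_2)_+(\tau)\,\varphi .
\]
\end{thm}

\proof Put $f=u_1-u_2$, $g=u_1^m-u_2^m$ and $\Omega=\{\varphi>0\}$. The functions $f$ and $g$ have the same sign. Let $F=k_r*f$ with $r\le1$. By \eqref{int} and \eqref{Lr}, $\partial_tF=-L_rg$, and $F\in W^{1,1}(\tau,t;L^1(\Omega))$.

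\step1{An obstacle problem} For $\lambda>0$ define
\[
\Phi(F)=\max_{0\le\phi\le\varphi}\Big\{\int F\phi-\frac\lambda2\int\phi\,L_r\phi\Big\}.
\]
The operator $L_r$ is bounded, symmetric and nonnegative on $L^2$, so a maximizer $\phi$ exists by weak$^*$ compactness. Taking variations we find, almost everywhere,
\[
\lambda L_r\phi\ge F\ \text{ on }\{\phi<\varphi\},\qquad\lambda L_r\phi\le F\ \text{ on }\{\phi>0\}.
\]
Since $\eta_r\ge0$, we also have $L_r\phi\ge L_r\varphi$ on $\{\phi=\varphi\}$ and $L_r\phi\le0$ on $\{\phi=0\}$. Use the two lower bounds for $L_r\phi$ where $g>0$, and the two upper bounds where $g<0$. This gives
\begin{equation}\label{pw}
-g\,L_r\phi\le-g_+L_r\varphi+\one_\Omega\big[g_+(L_r\varphi-F/\lambda)_++g_-F_+/\lambda\big].
\end{equation}

\step2{Differentiation in time} The functional $\Phi$ is Lipschitz on $L^1(\Omega)$, so $\Phi(F(\cdot))$ is absolutely continuous. If $\phi$ is a maximizer at a given time, then $\Phi(F(\cdot))-\int F(\cdot)\phi$ has a minimum at that time. Hence $\frac{\rm d}{{\rm d}t}\Phi(F)=-\int gL_r\phi$ at almost every time. We integrate and use \eqref{pw}. For each smooth $\zeta$ with $0\le\zeta\le\varphi$,
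\[
\int F(t)\zeta-\frac\lambda2\int\zeta L_r\zeta\le\int F_+(\tau)\varphi-\int_\tau^t\!\!\int g_+L_r\varphi
+\int_\tau^t\!\!\int_\Omega\big[g_+(L_r\varphi-F/\lambda)_++g_-F_+/\lambda\big].
\]

\step3{Passing to the limit} As $r\to0$, $F\to f$ in $L^1((\tau,t)\times\Omega)$ and $L_r\varphi\to L\varphi$ uniformly, with $|L_r\varphi|\le C_\varphi\psi$. By the assumption on $u_1$, both $g_+$ and $F_+$ are bounded on $(\tau,t)\times\Omega$ by a constant $K$ independent of $r$. Thus $g_-F_+\le|g|\min\{K,|F-f|\}$, which tends to $0$ in $L^1$. The last integral therefore converges to $\iint g_+(L\varphi-f/\lambda)_+$. This tends to $0$ with $\lambda$, because $f>0$ where $g>0$. We finish by taking the supremum over $\zeta$.\qed

\begin{cor}[Comparison]\label{c.comp}
Suppose in addition that $u_1\in L^\infty(\tau,t;L^1\cap L^\infty)$ and $u_1(\tau)\le u_2(\tau)$. Then $u_1\le u_2$ a.e.\ in $(\tau,t)\times\RR^d$.
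\end{cor}

\proof The function $z=\int_\tau^t(u_1^m-u_2^m)_+$ satisfies $Lz\le0$ and belongs to $L^q$, $q=\max\{1,1/m\}$. By Lemma \ref{l.max}, $z=0$. The use of this subharmonic function goes back to \cite{HP}; see also \cite{BPQ}.\qed

\section{Existence of solutions with measure data}\label{s.meas}

In Sections \ref{s.meas}--\ref{s.exp} we assume $m>m_c$. For $d>2s$ the next result is essentially contained in \cite{V,GMP15,RC}. We give a short proof valid in every dimension, based on the time shift of Pierre \cite{Pi}.

\begin{prop}\label{p.fin}
Let $\mu$ be a finite measure. There is exactly one solution $u(t)=S_t\mu$ with trace $\mu$ such that $\sup_t\|u(t)\|_1<\infty$ and $u(\tau+t)=S_tu(\tau)$ for all $t,\tau>0$. It satisfies \eqref{BC}--\eqref{smooth} with $M=\mu(\RR^d)$, and
\begin{equation}\label{dual}
u(t)+Lw(t)=\mu .
\end{equation}
The map $S_t$ preserves order. If $f_n\ge0$ are bounded in $L^1$ and $f_n\to\mu$ vaguely, then $S_tf_n\to S_t\mu$ in $L^1_\loc$.
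\end{prop}

\proof Let $q=\max\{1,1/m\}$. By \eqref{smooth}, solutions of this type with mass at most $M$ satisfy $\|u^m(t)\|_q\le C(M)t^{-\omega}$. Hence $\|w(t)\|_q\le C(M)t^{1-\omega}$, and \eqref{dual} holds.

\step1{Compactness} Let $u_n(t)=S_tf_n$ with $\|f_n\|_1\le M$. By \eqref{Lip} and \eqref{mv},
\[
\|u_n^m(t)-\eta_r*u_n^m(t)\|_1\le CMr^{2s}/t .
\]
For fixed $r$ and $t$, the functions $\eta_r*u_n^m(t)$ are bounded and equicontinuous by \eqref{smooth}. So $\{u_n(t)\}$ is precompact in $L^1_\loc$. By \eqref{Lip}, a subsequence converges in $C((0,\infty);L^1_\loc)$. The limit $u$ satisfies \eqref{BC}--\eqref{smooth} and \eqref{dual}. Corollary \ref{c.comp}, used in both directions, gives $u(\tau+t)=S_tu(\tau)$. Taking for $f_n$ the mollifications of $\mu$, we see that only uniqueness remains to be proved.

\step2{Uniqueness} Let $u_1,u_2$ be two such solutions, let $\delta>0$, and put $z(t)=w_1(t+\delta)-w_2(t)$. By \eqref{dual} and \eqref{mv},
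\begin{equation}\label{z}
z(t)=\eta_r*z(t)+G_r*\big(u_2(t)-u_1(t+\delta)\big).
\end{equation}
Thus $z$ is continuous for $t>0$, and $z(t)\ge-\eta_r*w_2(t)-C_\delta r^{2s}$. Fix $\varepsilon,T>0$. Choosing $r$ small, we see that $z>-\varepsilon$ when $t$ is small, and also when $|x|$ is large and $t\le T$.

Suppose that $z+\varepsilon t<-\varepsilon$ somewhere in $(0,T]\times\RR^d$. Then $z+\varepsilon t$ attains its minimum at some $(t_0,x_0)$. There $\partial_tz<0$, that is, $u_1(t_0+\delta,x_0)<u_2(t_0,x_0)$. For small $r$, \eqref{z} gives $z(t_0,x_0)>\eta_r*z(t_0)(x_0)\ge z(t_0,x_0)$, which is absurd. Hence $z\ge0$. Letting $\delta\to0$ we get $w_1\ge w_2$, and equality follows by symmetry.\qed

For an arbitrary Radon measure we define $S_t\mu=\lim_nS_t(\mu\one_{B_n})\in[0,\infty]$. The limit is increasing, and it inherits \eqref{BC} and the preservation of order. Pointwise statements refer to this representative. Uniqueness gives
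\begin{equation}\label{scale}
S_t(K\mu)=K\,S_{K^{m-1}t}\,\mu\qquad(K>0),
\end{equation}
as well as invariance under
\begin{equation}\label{zoom}
u(t,x)\mapsto\lambda^{-\kappa}u(t,x_0+\lambda x),\qquad\mu(E)\mapsto\lambda^{-d-\kappa}\mu(x_0+\lambda E).
\end{equation}

\section{Two-sided estimates above the critical exponent}\label{s.two}

At time $1$, a solution of height $\rho^\kappa$ diffuses over a distance $\rho$. The following definition asks that this height dominate both the nearby initial mass and the mass that arrives from far away.

\begin{defn}
A function $\rho:\RR^d\to(0,\infty)$ is an \emph{$A$-admissible radius} for $\mu$ if it is $\frac12$-Lipschitz and, for every $x$,
\[
{\rm(a)}\quad\mu\big(B_{\rho(x)}(x)\big)\le A\rho(x)^{d+\kappa},\qquad
{\rm(b)}\quad\int\rho(y)^{m\kappa}\,\psi_{\rho(x)}(x-y)\rd y\le A\rho(x)^\kappa .
\]
We denote by $H_A[\mu](x)$ the infimum of $\rho(x)^\kappa$ over all such $\rho$.
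\end{defn}

\begin{thm}[Two-sided estimates]\label{t.gen}
Let $m>m_c$. A Radon measure $\mu\ne0$ is the trace of a solution in some strip if and only if it has an $A$-admissible radius for some $A$. The solution is then unique, it extends to all times, and it is locally bounded for $t>0$. There is $A_0=A_0(m,s,d)$ such that for every $A\ge A_0$,
\[
u(t,x)\asymp t^{-\frac1{m-1}}\,H_A\big[t^{\frac1{m-1}}\mu\big](x)\qquad\text{for all }t>0,\ x\in\RR^d,
\]
with constants that depend only on $A,m,s,d$.
\end{thm}

\begin{thm}[Explicit form]\label{t.exp}
Let $m>m_1$. A Radon measure $\mu$ is the trace of a solution if and only if \eqref{crit} holds, and in that case the solution satisfies \eqref{main}.
\end{thm}

\noindent\textbf{Remarks.} (i) The datum $(1+|x|)^a$, $a\ge0$, has a solution if and only if $a<2s/m$. In that case $c(1+|x|)^{a/\kappa}$ is admissible. Otherwise (a) forces $\rho^\kappa\ge c(1+|x|)^a$, and the integral in (b) diverges. For $m>1$ there is no blow-up in finite time, in contrast with the case $s=1$ \cite{AC,BCP}.

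(ii) Concentrated data may grow faster. Let $m_1<m<1$ and $\mu=\sum_{j\in\mathbb Z^d}M_j\delta_j$ with $M_j\ge1$. Then \eqref{crit} reads $\sum_jM_j^\gamma\psi(j)<\infty$, where $\gamma=1-2s(1-m)\vartheta\in(0,m)$. The masses $M_j=(1+|j|)^a$ with $2s/m\le a<2s/\gamma$ give solutions outside the weighted classes of \cite{BV,RC}.

(iii) Formula \eqref{main} is false for $m_c<m\le m_1$. For $\mu=\delta_0$ and $t=1$ its right-hand side is comparable to $\psi$. But admissible radii satisfy $\rho\le C(1+|x|)$, so $u(1,x)\ge c(1+|x|)^\kappa$. If $m=m_1$, condition (b) improves this to $u(1,x)\ge c\,\psi(x)\log|x|$. These are the lower tail bounds found in \cite{V}.

\medskip
We first work with $u=S_t\mu$. Let $\rho$ be positive and $\frac12$-Lipschitz, and write $B^y=B_{\rho(y)}(y)$. For $z\in B^y$ and every $x$,
\begin{equation}\label{geo}
\rho(z)\asymp\rho(y),\qquad\rho(x)+|x-z|\asymp\rho(x)+|x-y|\asymp\rho(y)+|x-y| .
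\end{equation}
Also $\int\one_{B^y}(z)\rho(y)^{-d}\rd y\ge c$ for every $z$. Hence, for every measure $\nu$ and every $\phi\ge0$,
\begin{equation}\label{avg}
\int\phi\rd\nu\le C\int\Big(\sup_{B^y}\phi\Big)\,\frac{\nu(B^y)}{\rho(y)^d}\rd y .
\end{equation}
In particular, (a) implies
\begin{equation}\label{big}
\mu(B_R(x))\le CA\int_{B_{4R}(x)}\rho^\kappa\rd y\qquad\text{for }R\ge\rho(x).
\end{equation}

\subsection{Upper bounds}

\begin{prop}\label{p.up}
Let $\rho$ be $A$-admissible for $\mu$. There is $t_0\in(0,1]$, with $t_0=1$ if $m<1$, such that $u=S_t\mu$ satisfies
\[
u(t,x)\le Ct^{-d\vartheta}\rho(x)^\kappa,\qquad\int u^m(t,y)\,\psi_{\rho(x)}(x-y)\rd y\le Ct^{-\omega}\rho(x)^\kappa
\]
for $0<t\le t_0$ and all $x$. Here $t_0$ and $C$ depend only on $A,m,s,d$.
\end{prop}

\proof We couple a local mass with a supremum, as in \cite{BCP}. The supremum is estimated with Green functions and time monotonicity, as in \cite{BV15}. Put $h=\rho^\kappa$, so that $h^m=h\rho^{2s}$.

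\step1{Reduction} We may take $\mu$ finite. We may also assume $\inf h>0$. To see this, define $\tilde\rho$ by $\tilde\rho^\kappa=\max\{h,\ell^\kappa\}$. It is enough to check that $\tilde\rho$ is admissible uniformly in $\ell$, and then let $\ell^\kappa\to0$.

The constant $\ell^{m\kappa}$ contributes at most $C\tilde\rho(x)^\kappa$ to (b). So we only have to consider (a) and the contribution of $h^m$ to (b), at points where $h(x)<\ell^\kappa$. If $m>1$, then $\ell>\rho(x)$. Thus $\psi_\ell\le\psi_{\rho(x)}$, and (a) follows from \eqref{big} since $\rho\le3\ell$ in $B_{4\ell}(x)$. If $m<1$, then $\ell<\rho(x)$, and (a) holds because $d+\kappa<0$. For (b), note that $h\le C\ell^\kappa$ in $B^x$, while $\psi_\ell(x-\cdot)\le C\psi_{\rho(x)}(x-\cdot)$ outside $B^x$.

\step2{Local mass and tail} Define
\[
a(t)=1+\sup_x\frac{\int_{B^x}u(t)}{h(x)\rho(x)^d},\qquad
b(t)=\sup_x\frac{\int_{B^x}u^m(t)}{h^m(x)\rho(x)^d},\qquad
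N(t)=\sup_x\frac{u(t,x)}{h(x)} .
\]
By Step 1 and \eqref{smooth}, $a(t)$ and $t^{d\vartheta}N(t)$ are bounded. We have $b\le Ca^m$ if $m<1$, and $b\le CN^{m-1}a$ if $m>1$. By \eqref{geo}, \eqref{avg} and (b),
\begin{equation}\label{tail}
\int u^m(t,y)\,\psi_{\rho(x)}(x-y)\rd y\le Cb(t)h(x).
\end{equation}
Test \eqref{dual} with $\chi_{\rho(x)}(\cdot-x)$. Its support is covered by a bounded number of balls $B^y$ with $\rho(y)\asymp\rho(x)$. Therefore
\begin{equation}\label{a}
a(t)\le C+C\int_0^tb(\tau)\rd\tau .
\end{equation}

\step3{The case $m>1$} By \eqref{BC}, $Lu^m\le u/((m-1)t)$. Apply \eqref{mv} at $x$ with $r=\delta\rho(x)$, $0<\delta\le1$. Since $\eta_r\le C\delta^{-d}\rho(x)^{2s}\psi_{\rho(x)}$, estimate \eqref{tail} gives
\[
N^m\le C\delta^{-d}N^{m-1}a+C\delta^{2s}N/t .
\]
Choose $\delta^{2s}=\min\{1,tN^{m-1}/2C\}$. Then $N\le C\delta^{-d}a$, so for $t\le1$
\[
N\le C\big(a+a^{2s\vartheta}t^{-d\vartheta}\big)\le Ca\,t^{-d\vartheta}.
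\]
Now \eqref{a} becomes $a(t)\le C+C\int_0^t\tau^{-\omega}a^m\rd\tau$. Since $\omega<1$, we get $a\le2C$ on an interval $(0,t_0]$, and both estimates follow.

\step4{The case $m<1$} Here \eqref{a} gives $a,b\le C$ on $(0,1]$, which proves the second estimate. Take again $r=\delta\rho(x)$. Jensen's inequality in $B^x$ and \eqref{tail} outside $B^x$ give $\eta_r*u^m(t)(x)\le C\delta^{-dm}h^m(x)$. The function $W=\int_{t/2}^tu^m$ satisfies $LW\le u(t/2)$, and $W\ge ct\,u^m(t)$ by \eqref{BC}. Hence \eqref{mv} yields
\[
N(t)^m\le C\delta^{-dm}+C\delta^{2s}N(t/2)/t .
\]
Let $K=\sup_{t\le1}t^{d\vartheta}N(t)$ and $\delta=\varepsilon t^\vartheta$. We obtain $K^m\le C\varepsilon^{-dm}+C\varepsilon^{2s}K$ for all $\varepsilon\le1$. If $K\ge1$, the choice $\varepsilon^{2s}=cK^{m-1}$ gives $K^m\le CK^{md(1-m)/2s}$. Since $d(1-m)<2s$, we conclude that $K\le C$.\qed

\subsection{Lower bounds}

We start from two consequences of \eqref{int}. First, let $\nu$ have mass $M$ and be carried by $B_R$. Testing with $\chi_{R'}$, $R'\ge R$, and using H\"older's inequality or \eqref{smooth}, we get
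\begin{equation}\label{loss}
M-\int\chi_{R'}\,S_t\nu\le
\begin{cases}
CtM^m(R')^{d(1-m)-2s}&\text{if }m<1,\\
CM(tM^{m-1})^{2s\vartheta}(R')^{-2s}&\text{if }m>1.
\end{cases}
\end{equation}
Thus $S_t\nu$ has mass at least $M/2$ in the ball of radius $C\big(R+(tM^{m-1})^\vartheta\big)$. Second, $-L\chi_{1/2}\ge c\psi-C\one_{B_1}$. So every solution with $0<m<1$ satisfies
\begin{equation}\label{trick}
c\int_\tau^t\!\!\int u^m\psi\le\int_{B_1}u(t)+C\int_\tau^t\Big(\int_{B_1}u\Big)^m .
\end{equation}

\begin{prop}\label{p.low}
Let $\mu\ne0$ and $S_1\mu\in L^1_\loc$. Then $\mu$ has an $A_0$-admissible radius $\rho$ such that $\rho^\kappa\le C\,S_1\mu$ everywhere, with $A_0=A_0(m,s,d)$.
\end{prop}

\proof Let $u=S_t\mu$. It suffices to find a positive $1$-Lipschitz function $\sigma$ that satisfies (a) and (b) with a universal constant, and $\sigma^\kappa\le Cu(1)$. Then we take $\rho=\sigma/2$. Assume first that $\mu$ is finite. The constructions below commute with \eqref{zoom}, so we may check each property at $x=0$, assuming $\sigma(0)=1$.

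\step1{Good fast diffusion range} With $u(0)=\mu$, let
\[
\sigma(x)=\sup\Big\{R>0:\ \int_{B_R(x)}u(\tau)\le R^{d+\kappa}\ \text{ for all }0\le\tau\le1\Big\}.
\]
Since $d+\kappa<0$, this function is positive, finite and $1$-Lipschitz, and (a) holds.

Let $\sigma(0)=1$. For some $\tau\le1$ the mass of $u(\tau)$ in $B_2$ exceeds $2^{d+\kappa}$. Let $\nu\le u(\tau)\one_{B_2}$ have exactly that mass. By \eqref{loss} and \eqref{smooth}, $S_{2-\tau}\nu$ is bounded by $C$ and has mass at least $c$ in $B_C$. By comparison, $\int u^m(2)\psi\ge c$.

Now let $W=\int_1^2u^m$. By \eqref{BC}, $cu^m(2)\le W\le Cu^m(1)$, and so $LW\ge-u(2)\ge-CW^{1/m}$. Lemma \ref{l.wh} gives $W(0)\ge c$, hence $u(1,0)\ge c$. This proves $\sigma^\kappa\le Cu(1)$ everywhere.

Finally, $\sigma(0)=1$ and \eqref{trick} give $\int w(1)\psi\le C$. By \eqref{BC}, $w(1)\ge(1-m)u^m(1)\ge c\sigma^{m\kappa}$. This proves (b).

\step2{The porous medium case} Fix a nontrivial $0\le\xi\in C_c^\infty(\frac12,1)$ with $|\xi'|\le C\xi^{1/m}$; a high power of a bump function will do. Put $W=\int\xi(\tau)u^m(\tau)\rd\tau$. By H\"older's inequality, $LW=\int\xi'u\rd\tau\ge-CW^{1/m}$. By \eqref{BC}, $W\le Cu^m(1)$. Define $\sigma(x)$ as the unique root $R$ of
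\[
\psi_R*W(x)=R^\kappa .
\]
The left side decreases in $R$ and the right side increases. Since $\psi_{R+|x-y|}(y-\cdot)\le\psi_R(x-\cdot)$, the function $\sigma$ is $1$-Lipschitz.

If $\sigma(0)=1$, then $\int W\psi=1$, and Lemma \ref{l.wh} gives $W(0)\ge c$. Hence $\sigma^{m\kappa}\le CW$ everywhere. This proves $\sigma^\kappa\le Cu(1)$, and also (b).

For (a), let $\sigma(0)=1$ and suppose that $\mu(B_1)=\ell^{d+\kappa}$ with $\ell>1$. By \eqref{loss} and comparison, $u(\tau)$ has mass at least $\ell^{d+\kappa}/2$ in $B_{C\ell}$ for $\tau\le1$. Jensen's inequality gives $\int_{B_{C\ell}}W\ge c\ell^{d+m\kappa}$. So $1=\int W\psi\ge c\ell^\kappa$, and $\ell\le C$.

\step3{General measures} Let $\sigma_n$ correspond to $\mu\one_{B_n}$. In both constructions $\sigma_n^\kappa$ increases with $n$, and $\sigma_n^\kappa\le Cu(1)$. Hence $\sigma_n$ converges to a finite $1$-Lipschitz function $\sigma$. It is positive if $m>1$. If $m<1$ and $\sigma(x_0)=0$, then $Cu(1,x)\ge|x-x_0|^\kappa$, which is not locally integrable. So $\sigma>0$ in both cases. Conditions (a) and (b) pass to the limit by Fatou's lemma.\qed

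\section{The explicit formula and optimal local lower bounds}\label{s.exp}

In this section $r=r_\mu(1,\cdot)$, and
\[
P[\mu](x)=\int r(y)^{2s}\psi_{r(y)}(x-y)\rd\mu(y),\qquad E(x,R)=\int r(y)^{2s}\psi_R(x-y)\rd\mu(y).
\]
Let $\mu\ne0$. If $m<1$, then $r$ is positive, finite and $1$-Lipschitz. Moreover $\mu(B_R(y))\le R^{d+\kappa}$ for $R\le r(y)$, and the opposite inequality holds for $R>r(y)$.

If $m>1$, then $r$ is lower semicontinuous and $\mu(B_R(y))\le R^{d+\kappa}$ for $R>r(y)$. So the part of $\{r<a\}$ that lies in any ball of radius $a$ has measure at most $(2a)^{d+\kappa}$. By covering,
\begin{equation}\label{cover}
\mu\big(\{r<a\}\cap B_R(x)\big)\le CR^da^\kappa\qquad(0<a\le R).
\end{equation}
In particular $r>0$ $\mu$-almost everywhere.

\begin{lem}\label{l.real}
Let $m>m_1$ and $\mu\ne0$.

{\rm(i)} If \eqref{crit} holds, then $\mu$ has an $A_1$-admissible radius with $\rho^\kappa\le CP[\mu]$, where $A_1=A_1(m,s,d)$.

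{\rm(ii)} If $\rho$ is $A$-admissible for $\mu$, then \eqref{crit} holds and $P[\mu]\le C_A\rho^\kappa$.

{\rm(iii)} If in addition $m>1$, then $K\mu$ satisfies \eqref{crit} and $P[K\mu]\le C_{A,K}\rho^\kappa$ for every $K\ge1$.
\end{lem}

\proof \step1{Construction of the radius} Assume \eqref{crit}. Then $E$ is finite and positive. It is nonincreasing in $R$, while $R^{d+2s}E$ is nondecreasing. Since $\kappa>0$ or $\kappa<-d-2s$, the equation $E(x,R)=R^\kappa$ has a unique root $R=\sigma(x)$.

Let $a=\sigma(y)$, $b=\sigma(z)$ and $D=a+b+|y-z|$. Comparing the kernels, we find
\[
b^\kappa\le(D/b)^{d+2s}a^\kappa,\qquad a^\kappa\le(D/a)^{d+2s}b^\kappa .
\]
The first inequality if $m>1$, and the second if $m<1$, give $b/a\le(D/a)^\beta$. Here $\beta=(d+2s)/(d+2s+\kappa)$ if $m>1$, and $\beta=(d+2s)/|\kappa|$ if $m<1$. In both cases $\beta<1$, and therefore
\begin{equation}\label{sub}
\sigma(z)\le C\sigma(y)\big(1+|y-z|/\sigma(y)\big)^\beta .
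\end{equation}
It follows that $\sigma(z)+|y-z|\asymp\sigma(y)+|y-z|$, and then that
\[
J(y):=\int\sigma(z)^{2s}\psi_{\sigma(z)}(z-y)\rd z\le C .
\]

\step2{Condition {\rm(b)}} Normalize $x=0$ and $\sigma(0)=1$, so that $\psi(z)\asymp\psi_{\sigma(z)}(z)$. One of the numbers $1+|z|$ and $\sigma(z)+|z-y|$ is at least $(1+|y|)/2$. Hence
\[
\psi_{\sigma(z)}(z-y)\,\psi(z)\le C\psi(y)\big[\psi_{\sigma(z)}(z-y)+\psi_{\sigma(z)}(z)\big].
\]
Since $\sigma(z)^{m\kappa}=\sigma(z)^{2s}E(z,\sigma(z))$, Fubini's theorem gives
\[
\int\sigma^{m\kappa}\psi\rd z\le C\int r(y)^{2s}\psi(y)\,[J(y)+J(0)]\rd\mu(y)\le CE(0,1)=C .
\]

\step3{End of the proof of {\rm(i)} for $m>1$} If $\mu(B_R(x))>R^{d+\kappa}$, then \eqref{cover} with $a=cR$ gives $E(x,R)\ge cR^\kappa$, and so $\sigma(x)\ge cR$. Thus $r\le C\sigma$, which implies (a) for $\sigma$. By \eqref{sub}, $r(y)+|x-y|\le C(\sigma(x)+|x-y|)$. So $\sigma(x)^\kappa=E(x,\sigma(x))\le CP[\mu](x)$. The function $\rho(x)=\inf_y\{\sigma(y)+|x-y|/2\}$ is $\frac12$-Lipschitz, and $c\sigma\le\rho\le\sigma$ by \eqref{sub}. It has the required properties.

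\step4{End of the proof of {\rm(i)} for $m<1$} Let $y_0$ minimize $r(y)+|y-x|/8$, and put $a=r(y_0)\le r(x)$. Then $B_{2a}(y_0)\subset B_{10r(x)}(x)$. On this ball $r\ge3a/4$, and its measure is at least $(2a)^{d+\kappa}$. Since $d+\kappa+2s<0$, we get $E(x,r(x))\ge c\,r(x)^\kappa$. Hence $\sigma\le C_1r$ for some $C_1\ge1$. Put $\rho(x)=\inf_y\{\sigma(y)/C_1+|x-y|/2\}$. Then $\rho\asymp\sigma$ and $\rho\le r$, so $\rho$ is admissible.

It remains to show that $\sigma^\kappa\le CP[\mu]$. Split $E(x,\sigma(x))$ into the integrals outside and inside $B_{r(x)}(x)$. This gives, at the point $x$,
\[
\sigma^\kappa\le CP[\mu]+C\sigma^\kappa(\sigma/r)^{|\kappa|-d-2s}.
\]
If $\sigma(x)\le cr(x)$ with $c$ small, the last term is absorbed. Otherwise $r(y)+|x-y|\le C(\sigma(x)+|x-y|)$ for all $y$, and we conclude as in Step 3.

\step5{Proof of {\rm(ii)} for $m<1$} Condition (a) gives $r\ge c\rho$. We use \eqref{avg} with the radius $r/2$, then $m\kappa<0$, and finally \eqref{geo} and (b):
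\[
P[\mu](x)\le C\int r(y)^{m\kappa}\psi_{r(y)}(x-y)\rd y\le C\int\rho(y)^{m\kappa}\psi_{\rho(y)}(x-y)\rd y\le C\rho(x)^\kappa .
\]
Since $r(y)\le r(0)+|y|$, the finiteness of $P[\mu](0)$ implies \eqref{crit}.

\step6{Proof of {\rm(ii)} and {\rm(iii)} for $m>1$} Restricting the integral in (b) to $B^y$, we obtain
\begin{equation}\label{grow}
\rho(y)\le C\rho(x)\big(1+|x-y|/\rho(x)\big)^\beta .
\end{equation}
By \eqref{big}, $\mu(B_R(x))\le CR^{d+\kappa}(\rho(x)/R)^{(1-\beta)\kappa}$ for $R\ge\rho(x)$. So the radius $r$ of the measure $K\mu$ satisfies $r\le C\rho$, where $C$ now depends on $A$ and $K$. By \eqref{avg}, (a) and (b),
\[
\int\rho(y)^{2s}\psi_{\rho(x)}(x-y)\rd\mu(y)\le C\rho(x)^\kappa .
\]
This proves \eqref{crit} for $K\mu$, and it bounds the part of $P[K\mu](x)$ outside $B^x$. Inside $B^x$ we have $r\le C\rho(x)$. By \eqref{cover}, applied to $K\mu$ on balls of radius $a$, the set $\{a/2\le r<a\}$ contributes at most $Ca^\kappa$. Summing over dyadic $a\le C\rho(x)$ ends the proof.\qed

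\noindent{\sl Proof of Theorems \ref{t.gen} and \ref{t.exp} for $u=S_t\mu$.~}
Let $\rho$ be $A$-admissible for $\mu$. We claim that every multiple of $\mu$ has an admissible radius, and that
\begin{equation}\label{upper}
S_1\mu\le C_A\,\rho^\kappa .
\end{equation}
If $m<1$, \eqref{upper} is Proposition \ref{p.up}. By \eqref{BC}, $S_t\mu$ is then locally bounded for all $t\ge1$, and we apply \eqref{scale} and Proposition \ref{p.low}. If $m>1$, Lemma \ref{l.real} gives for each $K\ge1$ an $A_1$-admissible radius $\rho_K$ for $K\mu$, with $\rho_K^\kappa\le C_{A,K}\rho^\kappa$. Choose $K^{m-1}=1/t_0(A_1)$. Then $KS_1\mu=S_{t_0}(K\mu)\le C\rho_K^\kappa$, which is \eqref{upper}.

Now apply Proposition \ref{p.up} to the multiples of $\mu$. We find that $S_t\mu$ is locally bounded for $t>0$ and that $w(t)\in L^1_s$ for all $t$. By monotone convergence \eqref{dual} holds, so $S_t\mu$ is a global solution with trace $\mu$. If $m>1$, \eqref{grow} also gives
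\begin{equation}\label{growth}
S_t\mu(x)\le C_{\mu,T}\,t^{-d\vartheta}(1+|x|)^{\beta\kappa}\qquad(0<t\le T),\qquad\text{with }\beta<1 .
\end{equation}
Conversely, if $S_t\mu\in L^1_\loc$ for a single $t>0$, then a multiple of $\mu$ has an admissible radius by Proposition \ref{p.low}. By the claim, so does $\mu$.

Proposition \ref{p.low} and \eqref{upper} give $S_1\mu\asymp H_A[\mu]$ for $A\ge A_0$. For $m>m_1$, Lemma \ref{l.real} shows that \eqref{crit} is equivalent to the existence of an admissible radius, and that $S_1\mu\asymp P[\mu]$. Other times follow from \eqref{scale}. Theorem \ref{t.trace} below shows that there are no other solutions.\qed

\begin{cor}[Optimal local lower bounds]\label{c.low}
Let $m>m_1$, and let $u$ be a solution whose trace satisfies $\mu(B_R)\ge M>0$. Put $\ell=(tM^{m-1})^\vartheta$. Then for all $t>0$ and $x\in\RR^d$,
\[
u(t,x)\ge\frac{c}{(R+\ell+|x|)^{d+2s}}\times
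\begin{cases}
t\,M^m(R+\ell)^{-d(m-1)}&\text{if }m>1,\\
M\ell^{2s}&\text{if }m_1<m<1 .
\end{cases}
\]
For all $M,R,t,x$ there is such a solution for which the reverse inequality holds, with $C$ in place of $c$.
\end{cor}

\proof By comparison and \eqref{scale}, we may assume that $t=1$ and that $\mu$ has mass $M=\ell^{d+\kappa}$ and is carried by $B_R$. If $m<1$, then $\ell\le r\le\ell+2R$ on $B_R$. If $m>1$, then $r\le\ell$, and by \eqref{cover} we have $r^\kappa\ge cM(R+\ell)^{-d}$ on a set of measure at least $M/2$. In both cases \eqref{main} gives the lower bound.

For the converse, take a ball $B'\subset B_R$ of radius $R/4$ at distance $|x|+R/4$ from $x$. If $m<1$, put all the mass at its centre, where then $r=\ell$. If $m>1$, spread it uniformly over $B'$. Then $r^\kappa\le CM(R+\ell)^{-d}$, and $r=\ell$ on $B'$ when $\ell>2R$. Apply \eqref{main} again.\qed

\noindent\textbf{Remark.} For $\ell\ge R$ and $|x|\le R$ we recover the bound $cM^{2s\vartheta}t^{-d\vartheta}$ of \cite{BV}. For small times the optimal rate is $t$ if $m>1$. If $m_1<m<1$ it is $t^{2s\vartheta}$, which is larger than the rate $t^{1/(1-m)}$ of \cite[Theorem 4.1]{BV}.

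\section{Initial traces and uniqueness}\label{s.trace}

\begin{lem}[Ordered solutions]\label{l.ord}
Let $m>0$. Let $u\ge v$ be solutions in $(0,T)\times\RR^d$ with $\int_0^tu^m\in L^1_s$ for $t<T$, both satisfying \eqref{dual} with the same $\mu$. If $m>1$, assume that $v$ satisfies \eqref{growth}. Then $u=v$.
\end{lem}

\proof Put $f=u-v$, $g=u^m-v^m$ and $z(t)=\int_0^tg$. These are nonnegative, and $Lz=-f$. Fix $T'<T$. In this proof, constants may depend on $u$, $v$ and $T'$. The function $\Theta(R)=\int z(T')\psi_R$ decreases to $0$, and
\begin{equation}\label{dy}
\Theta(R)\le C\sum_{k\ge0}(2^kR)^{-d-2s}\int_{B_{2^kR}}z(T') .
\end{equation}
Use \eqref{mv}, and test $Lz=-f$ with $\chi_{3R}$. For a.e.\ $t\le T'$ this gives
\begin{equation}\label{zf}
z(t)\le CR^{2s}\Theta(R)\quad\text{a.e.\ in }B_{3R},\qquad\int_{B_{3R}}f(t)\le CR^d\Theta(R).
\end{equation}

\step1{The case $m<1$} Since $g\le f^m$, we get $\int_{B_R}z(T')\le CR^d\Theta(R)^m$. By \eqref{dy}, $R^{2s}\Theta(R)\le C\Theta(R)^m\to0$. Then \eqref{zf} gives $z=0$.

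\step2{An energy estimate} Suppose $\Theta>0$. We claim that
\begin{equation}\label{en}
\int_0^{T'}\!\!\int_{B_R}fg\le CR^{d+2s}\Theta(R)^2 .
\end{equation}
Mollify $f,g,z$ in space, at a scale smaller than $R$. This preserves their signs and the relations $z_t=g$, $f=-Lz$. By Fatou's lemma it suffices to prove \eqref{en} for the mollified functions.

Let $K=CR^{2s}\Theta(R)$ be an upper bound for $z$ in $B_{2R}$, and put
\[
V=z\one_{B_{2R}}+2K\chi_R-K,\qquad Y=\Gamma(V).
\]
Here $\Gamma$ is smooth and convex, $\Gamma=0$ on $(-\infty,0]$, and $\Gamma'=1$ on $[K,\infty)$. The function $Y$ is smooth in $x$ and supported in $B_{3R/2}$, with $0\le Y\le2K$ and $Y_t\ge0$. Also $\Gamma'(V)=1$ in $B_R$. Outside $B_{3R/2}$ we have $LY\le0$. Inside, convexity gives
\[
LY\le\Gamma'(V)LV\le\Gamma'(V)\big(-f+C\Theta(R)\big).
\]
Since $f(0)=0$ and $f_t=-Lg$,
\[
\int fY(T')=\int_0^{T'}\!\!\int(fY_t-g\,LY)\ge\int_0^{T'}\!\!\int_{B_R}fg-C\Theta(R)\int_{B_{2R}}z(T').
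\]
Now \eqref{en} follows from \eqref{zf}.

\step3{The case $m>1$} For $R\ge1$ we have $v\le\lambda(t):=Ct^{-d\vartheta}R^{\beta\kappa}$ in $B_R$. Where $u\le2\lambda$, we have $g\le C\lambda^{m-1}f$. Elsewhere $f\ge\lambda$, so $g\le fg/\lambda$. Since $\omega<1$, estimates \eqref{zf} and \eqref{en} give
\[
\int_{B_R}z(T')\le CR^{d+2s\beta}\Theta(R)+CR^{d+2s-\beta\kappa}\Theta(R)^2\le CR^{d+2s-\gamma}\Theta(R)
\]
for some $\gamma>0$. By \eqref{dy}, $\Theta(R)\le CR^{-\gamma}\Theta(R)$. For large $R$ this contradicts $\Theta>0$.\qed

\begin{thm}[Existence of the trace and uniqueness]\label{t.trace}
Let $m>m_c$. Every solution $u$ in $(0,T)\times\RR^d$ has an initial trace $\mu$, and $u=S_t\mu$ almost everywhere.
\end{thm}

\proof \step1{Positive times} Let $\tau>0$ be a regular time. Apply Corollary \ref{c.comp} to the solutions with data $\min\{u(\tau),n\}\one_{B_n}$ and let $n\to\infty$. We get $S_tu(\tau)\le u(\tau+t)$. So $S_tu(\tau)$ is locally integrable for a.e.\ small $t$. By Section \ref{s.exp} it is a solution, and it satisfies \eqref{growth} if $m>1$. Lemma \ref{l.ord} gives $u(\tau+t)=S_tu(\tau)$.

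\step2{The trace} Take regular times $t_1$ and $\tau_k\downarrow0$, with $\tau_k<t_1/2$. If $u(t_1)=0$, then $u(\tau_k)=0$ by positivity, and $u=0$. Otherwise choose $x_0$ such that $S_{t_1-\tau_k}u(\tau_k)(x_0)=u(t_1,x_0)\in(0,\infty)$ for all $k$.

Let $\rho_k$ be the radius given by Proposition \ref{p.low} for the datum $(t_1-\tau_k)^{1/(m-1)}u(\tau_k)$. By that proposition and \eqref{upper}, $\rho_k(x_0)$ stays between two positive constants. The second estimate of Proposition \ref{p.up} then bounds the integral of $u^m\psi$ over $(\tau_k,\tau_k+t_0t_1/2)\times\RR^d$, uniformly in $k$. Hence $w(t)\in L^1_s$. By \eqref{int}, $u(\tau)$ converges in distributions to $\mu:=u(t_1)+Lw(t_1)$. The limit is nonnegative, so it is a Radon measure and the convergence is vague.

\step3{Identification} We follow the localization used by Dahlberg and Kenig \cite{DK}. By Step 1, $S_t(\chi_Ru(\tau_k))\le u(\tau_k+t)$. Proposition \ref{p.fin} lets us pass to the limit, so $S_t(\chi_R\mu)\le u(t)$. Letting $R\to\infty$ we get $S_t\mu\le u$. Section \ref{s.exp} and Lemma \ref{l.ord} give equality.\qed

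\section{Very fast diffusion range}\label{s.vfd}

Let $0<m<1$, $p=1/(1-m)$ and $0\le u_0\in L^1_\loc$. Put $f_n=\min\{u_0,n\}\one_{B_n}$. Let $W_{t,n}$ be the solution of the elliptic equation
\[
LW+(W/t)^{1/m}=f_n,
\]
see the Appendix. By Lemma \ref{l.max} it increases with $n$, and we call its limit $W_t$. The next result includes the range $m\le m_c$.

\begin{thm}\label{t.vfd}
A solution with trace $u_0$ exists if and only if $W_1\in L^1_s$. It is then unique and global. For $0<t<T$ it satisfies, almost everywhere,
\[
W_{t/p}\le\int_0^tu^m\rd\tau\le{\rm e}\,W_t,\qquad
\frac{p\,t^{mp}}{T^p}\big(W_{T/p}-{\rm e}\,W_t\big)\le u^m(t)\le\frac{{\rm e}\,p}{t}\,W_t .
\]
\end{thm}

\proof \step1{Bounded data} Let $u=S_tf_n$. By \eqref{BC},
\begin{equation}\label{wbc}
u^m(t)\le p\,w(t)/t,\qquad w(T)-w(t)\le T^pt^{-mp}u^m(t)/p .
\end{equation}
So $Lw(t)+(pw(t)/t)^{1/m}\ge f_n$, and Lemma \ref{l.max} gives $w(t)\ge W_{t/p,n}$. Next let $\widetilde W=\int_0^\infty{\rm e}^{-\tau/t}u^m\rd\tau$. By Jensen's inequality,
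\[
L\widetilde W=f_n-\frac1t\int_0^\infty{\rm e}^{-\tau/t}u\rd\tau\le f_n-(\widetilde W/t)^{1/m}.
\]
Hence $w(t)\le{\rm e}\widetilde W\le{\rm e}W_{t,n}$. The bounds for $u^m$ follow from \eqref{wbc}.

\step2{General data} Let $u=\lim S_tf_n$. By \eqref{wbc}, $w(t)/t^p$ is nonincreasing. So the condition $w(t)\in L^1_s$ does not depend on $t$, and by Step 1 it is equivalent to $W_1\in L^1_s$. When it holds, \eqref{dual} passes to the limit, and $u$ is a solution with the stated bounds.

Let $\tilde u$ be any solution with trace $u_0$. Its local masses are bounded as $t\to0$, so \eqref{trick} shows that $0$ is a regular time. Corollary \ref{c.comp} gives $u\le\tilde u$. Thus $W_1\in L^1_s$, and $u=\tilde u$ by Lemma \ref{l.ord}.\qed

\subsection{The extinction time}

Let $0<m<m_c$, so that $d>2s$, and let $I=L^{-1}$ be the Riesz potential. For $u_0\ne0$, denote by $\Lambda(u_0)\le\infty$ the least constant such that
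\[
I\big((Iu_0)^{1/m}\big)\le\Lambda\,Iu_0\quad\text{a.e.},
\]
with $\Lambda=\infty$ if $Iu_0\equiv\infty$. Extinction in finite time was known for data in $L^{d(1-m)/2s}$ \cite{BV} and in the corresponding weak space \cite{VV,BPQ}. The following condition is both necessary and sufficient.

\begin{thm}\label{t.ext}
The extinction time $T\le\infty$ of the solution with datum $u_0\ne0$ satisfies
\[
\Lambda(u_0)^m\le T\le C\Lambda(u_0)^m .
\]
\end{thm}

\proof Let $u_n=S_tf_n$. By Lemma \ref{l.max},
\begin{equation}\label{pot}
Iu_n(t)+w_n(t)=If_n .
\end{equation}

\step1{Lower bound} If $u(T)=0$, then \eqref{pot} gives $Iu_0=w(T)\in L^1_s$. By H\"older's inequality, $w(T)^{1/m}\le T^{1/m-1}\int_0^Tu$. Apply $I$ and use $Iu(t)\le Iu_0$. We get $\Lambda\le T^{1/m}$.

\step2{Upper bound} Let $\Lambda<\infty$ and $Z=Iu_0+\Lambda^{-1}I((Iu_0)^{1/m})$. Then $Iu_0\le Z\le2Iu_0$, and so $Z\le2\Lambda^m(LZ)^m$. For a constant $B$ to be chosen, put
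\[
\delta_j=B\Lambda^m2^{-j(1-m)},\qquad t_0=\delta_0,\qquad t_{j+1}=t_j+\delta_j\le2t_j,\qquad U_j=Iu_n(t_j).
\]
By \eqref{pot} and \eqref{BC}, $U_j-U_{j+1}\ge c\,\delta_ju_n^m(t_{j+1})$. We prove by induction that $U_j\le2^{-j}Z$, which is clear for $j=0$. On the set $\{U_{j+1}>2^{-j-1}Z\}$ the induction hypothesis gives
\[
c\,\delta_ju_n^m(t_{j+1})\le2^{-j-1}Z\le2^{-j}\Lambda^m(LZ)^m .
\]
If $cB\ge2$, this implies $L(U_{j+1}-2^{-j-1}Z)\le0$ on that set. Lemma \ref{l.max} completes the induction. So every $u_n$ vanishes at the time $\lim t_j=C\Lambda^m$, and so does $u$.\qed

\noindent\textbf{Remarks.} (i) The quantity $\Lambda$ comes from the work of Maz'ya and Verbitsky on trace inequalities \cite{MV}. They show that it is finite exactly when $\int_Ku_0\le C\,{\rm Cap}_{2s,p}(K)$ for all compact sets $K$, where ${\rm Cap}_{2s,p}$ is the Riesz capacity.

(ii) Theorem \ref{t.ext} removes the extinction time and the Lebesgue assumption from the lower bound of \cite[Theorem 5.1]{BV}. Let $M=\int_{B_R}u_0>0$ and $\Lambda_R=\Lambda(u_0\one_{B_R})<\infty$. For $0<t\le cR^{2s-d(1-m)}M^{1-m}$ and a.e.\ $x\in\RR^d$,
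\[
u(t,x)\ge c\Big(\frac t{\Lambda_R}\Big)^{\frac1{1-m}}\Big(\frac{M}{(R+|x|)^{d-2s}}\Big)^{\frac1m}.
\]
Indeed, let $v\le u$ have datum $u_0\one_{B_R}$ and extinction time $T\le C\Lambda_R^m$. The first line of \eqref{loss} holds for all $m<1$, and gives $Iv(t)\ge cM(R+|x|)^{2s-d}$. On the other hand, $Iv(t)=\int_t^Tv^m\le T^pt^{-mp}v^m(t)/p$ by \eqref{pot} and \eqref{wbc}.

\medskip
\noindent\textbf{Open problem.} We have not found matching pointwise bounds for $u$ when $m\le m_c$. Because of extinction, they would presumably involve the data at two different time scales.

\section{Appendix. Known results and linear tools}

\subsection{The semigroup}

We use the following results from \cite{PQRV}, together with the estimates of B\'enilan and Crandall \cite{BC}. Let $0\le f\in L^1$, with $f$ also bounded if $m\le m_c$, and put $M=\|f\|_1$. There is a solution $u(t)=S_tf$ in $C([0,\infty);L^1)$ with $u(0)=f$. The maps $S_t$ form an order-preserving semigroup of $L^1$ contractions, and they do not increase the $L^1$ and $L^\infty$ norms. Moreover,
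\begin{gather}
t^{1/(m-1)}u(t)\ \text{ is nondecreasing if }m>1,\ \text{ and nonincreasing if }m<1,\label{BC}\\
\|\partial_tu(t)\|_1=\|Lu^m(t)\|_1\le CM/t .\label{Lip}
\end{gather}
If $m>m_c$, then $u$ is continuous for $t>0$, it is positive unless $f=0$, and
\begin{equation}\label{smooth}
\|u(t)\|_\infty\le CM^{2s\vartheta}t^{-d\vartheta}.
\end{equation}
For bounded $f$ and $t>0$, the resolvent equation $V+tLV^m=f$ has a nonnegative solution $V\in L^1\cap L^\infty$. The function $W$ of Section \ref{s.vfd} is $tV^m$.

\subsection{A mean value formula}

Take the Green function and the Poisson kernel of the ball $B_{r'}$, with pole at the origin; see \cite{Bu} for their expressions in all dimensions. The Poisson kernel equals $c\,(r')^{2s}(|y|^2-(r')^2)^{-s}|y|^{-d}$ for $|y|>r'$. Let $G_r$ and $\eta_r$ be their averages over $r'\in(r/2,r)$. Both are radial and nonnegative, $G_r$ is supported in $\overline B_r$, and
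\[
\int G_r=c_0r^{2s},\qquad\int\eta_r=1,\qquad\eta_r\le Cr^{2s}\psi_r,\qquad\eta_r(y)\ge cr^{2s}|y|^{-d-2s}\ \text{ for }|y|>r .
\]
Let $f\in L^1_s$ be such that $Lf$ is a locally finite signed measure. The representation formula in balls, applied to mollifications of $f$, gives
\begin{equation}\label{mv}
f=\eta_r*f+G_r*Lf
\end{equation}
almost everywhere. It holds everywhere if $f$ and $Lf$ are continuous. The kernel $k_r=G_r/(c_0r^{2s})$ is a compactly supported approximate identity, and for every $f\in L^1_s$,
\begin{equation}\label{Lr}
k_r*Lf=L_rf:=\frac{f-\eta_r*f}{c_0r^{2s}} .
\end{equation}

\begin{lem}[Maximum principle]\label{l.max}
Let $f\in L^1_s$ with $f_+\in L^b$ for some $1\le b<\infty$. Suppose that $Lf\le0$ in distributions, or that $Lf\in L^1_\loc$ and $Lf\le0$ a.e.\ on $\{f>0\}$. Then $f\le0$.
\end{lem}

\proof In the second case, Kato's inequality $Lf_+\le\one_{\{f>0\}}Lf$ gives $Lf_+\le0$. In both cases \eqref{mv} yields $f_+\le\eta_r*f_+\le Cr^{-d/b}\|f_+\|_b$. Let $r\to\infty$.\qed

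The last lemma uses the nonlocal touching argument of Silvestre \cite{Si}.

\begin{lem}[Weak Harnack inequality]\label{l.wh}
Let $W\ge0$ be bounded and continuous, with $LW$ continuous and $LW\ge-C_0W^{1/m}$. Then
\[
\int W\psi\le C\big(W(0)+C_0W(0)^{1/m}\big).
\]
\end{lem}

\proof Let $\lambda>W(0)$. The function $V=W-\lambda\chi$ attains a negative minimum at some $x_0\in B_{3/2}$. There $W(x_0)<\lambda$, so $-LV(x_0)\le C_0\lambda^{1/m}+C\lambda$. By \eqref{Lr} and the lower bound for $\eta_r$,
\[
-(k_r*LV)(x_0)\ge c\int_{|y-x_0|>r}\big(V(y)-V(x_0)\big)\psi(y)\rd y .
\]
Let $r\to0$ and use $V-V(x_0)\ge W-\lambda\chi$. Then let $\lambda\downarrow W(0)$.\qed

\end{document}
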